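# The flux conjecture for symplectic homeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the flux group of the group of symplectic homeomorphisms is discrete for every closed symplectic manifold. More precisely, flux extends to a $C^0$-continuous homomorphism from an open subgroup of the symplectic homeomorphism group onto the quotient of $H^1(M;\mathbb R)$ by a discrete subgroup. We also prove the Lagrangian $C^1$-flux conjecture for every Lagrangian whose Floer cohomology has maximal rank.

## 1. Introduction

Let $(M,\omega)$ be a closed connected symplectic manifold, with groups $\mathrm{Ham}\subset\mathrm{Symp}_0\subset\mathrm{Symp}$. The flux of a path of maps assigns to a loop in $M$ the symplectic area that it sweeps out. Lalonde, McDuff and Polterovich [LMP] consider three subgroups of $H^1(M;\mathbb R)$:

- $\Gamma$, the fluxes of loops in $\mathrm{Symp}_0$;
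- $\Gamma_0$, the fluxes of symplectic isotopies whose endpoint is a $C^0$-limit of Hamiltonian diffeomorphisms;
- $\Gamma_{\rm top}$, the fluxes of loops of maps $M\to M$ based at the identity.

The flux conjecture says that $\Gamma$ is discrete. The $C^0$-flux conjecture says that $\Gamma_0=\Gamma$.

### Previous results

The main theorem of [LMP] proves that $\Gamma$ is discrete under hypotheses on $\pi_2(M)$. Ono [O1] removed all the hypotheses.

On the $C^0$ side, [LMP] proves $\Gamma_0\subset\Gamma_{\rm top}$ for Lefschetz manifolds. Buhovsky [Bu] proved in general that $\Gamma_0\subset\Gamma_{\rm top}+\overline{\Gamma^e_{\rm top}}$, where $\Gamma^e_{\rm top}$ comes from loops with contractible orbits. He also proved that flux is $C^0$-continuous on smooth *paths*.

Atallah and Shelukhin have announced further cases of the $C^0$-flux conjecture, and a local exactness theorem for graphs of $C^0$-small *Hamiltonian* diffeomorphisms of any closed $M$; see [ACLS, §1]. The $C^0$-continuity of flux on the group $\mathrm{Symp}_0$, which would imply the $C^0$-flux conjecture, is discussed in [AMW].

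### New results

Fix a Riemannian metric and put $\|f\|=\max_x d(f(x),x)$. Let $\mathrm{Sympeo}$ and $\overline{\mathrm{Ham}}$ be the closures of $\mathrm{Symp}$ and $\mathrm{Ham}$ in $\mathrm{Homeo}(M)$, with the $C^0$-topology (see [OM]).

A $C^0$-small $f\in\mathrm{Symp}$ is joined to the identity along short geodesics. The flux of this homotopy is the *short flux* $s(f)\in H^1(M;\mathbb R)$. It extends continuously to small elements of $\mathrm{Sympeo}$, and so defines the flux of any continuous path in $\mathrm{Sympeo}$ (§2). For small $\varepsilon>0$ define the group

$$\Gamma(\varepsilon)=\Big\{\sum_{i=1}^m s(f_i)\ :\ m\ge1,\ f_i\in\mathrm{Sympeo},\ \|f_i\|<\varepsilon,\ f_1\cdots f_m=\mathrm{id}\Big\}.$$

Let $\mathcal G_\varepsilon\subset\mathrm{Sympeo}$ be the subgroup generated by all $f$ with $\|f\|<\varepsilon$. It is open and closed. Hence it contains the identity component of $\mathrm{Sympeo}$, and in particular the closure of $\mathrm{Symp}_0$.

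**Theorem A.** *For every closed connected $(M,\omega)$ and all sufficiently small $\varepsilon$, the group $\Gamma(\varepsilon)$ is discrete, and*
$$\Gamma\subset\Gamma_0\subset\Gamma(\varepsilon)\subset\Gamma_{\rm top}.$$
*Moreover:*

1. *The fluxes of continuous loops in $\mathrm{Sympeo}$ form a discrete group.*
2. *Flux extends from $\mathrm{Symp}_0$ to a $C^0$-continuous homomorphism $\mathcal G_\varepsilon\to H^1(M;\mathbb R)/\Gamma(\varepsilon)$ onto a Lie group of dimension $b_1(M)$. Its kernel contains $\overline{\mathrm{Ham}}$.*
3. *Every sufficiently $C^0$-small $f\in\overline{\mathrm{Ham}}$ has $s(f)=0$.*

Theorem A contains Ono's theorem and sharpens the inclusions of [LMP] and [Bu]. Part 3 recovers the local exactness announced by Atallah and Shelukhin, from which the assertions that $\Gamma_0$ is discrete and lies in $\Gamma_{\rm top}$ can also be deduced.

The discreteness of $\Gamma(\varepsilon)$ and parts 1 and 2 go beyond that announcement. Local exactness concerns a single small map that is known to be Hamiltonian. Theorem A controls relations of unbounded length among small maps that need not be smooth, and that need not lie in $\mathrm{Symp}_0$ when they are.

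We do not prove the $C^0$-flux conjecture in general. The following cases are a by-product, and they may overlap with the announced ones.

**Corollary B.** *Suppose that, for some $\kappa\in\mathbb R$, one of the following holds:*

*(i) $[\omega]-\kappa c_1$ vanishes on all tori;*

*(ii) $[\omega]-\kappa c_1$ vanishes on $\pi_2(M)$, and loops in $\mathrm{Symp}_0$ realize all the orbit classes in $\pi_1(M)$ that loops of maps do.*

*Then $\Gamma(\varepsilon)=\Gamma$ for small $\varepsilon$. Hence $\mathrm{Flux}:\mathrm{Symp}_0\to H^1(M;\mathbb R)/\Gamma$ is $C^0$-continuous, and the $C^0$-flux conjecture holds for $M$.*

The orbit condition in (ii) is automatic if $\chi(M)\ne0$ or if $\pi_1(M)$ has trivial centre [Go].

The paper [LMP] also asks whether the Hamiltonian orbit of a Lagrangian is $C^1$-closed. This fails for some of Chekanov's tori [ACLS]. It holds for unobstructed Lagrangians with zero Maslov class [O2], and under a rationality hypothesis [ACLS]; see also [BCL].

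Call a closed connected relatively spin Lagrangian $L$ *wide* if it has a bounding cochain $b$ with $\dim HF((L,b),(L,b))=\dim H^*(L;\mathbb R)$.

**Theorem C.** *The Hamiltonian orbit of a wide Lagrangian in a closed symplectic manifold is $C^1$-closed in the space of Lagrangian submanifolds.*

The proofs have two steps. Section 4 shows that a wide object of the Fukaya category is supported on only finitely many small non-exact deformations of a given Lagrangian. Sections 5 and 6 show that $C^0$-small symplectomorphisms with zero short flux, after a doubling, preserve the set of objects supported on the diagonal. This property is closed under composition, which is what handles long relations.

## 2. Short flux

For a small $f\in\mathrm{Symp}$, let $c_f:[0,1]\times M\to M$ be the geodesic homotopy from the identity to $f$. The form $\int_0^1\iota_{\partial_t}c_f^*\omega\,dt$ is closed because $f^*\omega=\omega$, and $s(f)$ is its class.

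Any two sufficiently small homotopies from the identity to $f$ are homotopic relative to their ends. For small maps it follows that:

- $s(fg)=s(f)+s(g)$ and $s(f\times g)=(s(f),s(g))$;
- $s(hfh^{-1})=s(f)$ for a fixed $h\in\mathrm{Symp}_0$, once $f$ is small enough;
- $s(f_1)$ is the flux of any small symplectic isotopy $f_t$ starting at the identity.

Identify a neighbourhood of the diagonal in $(M\times M,-\omega\oplus\omega)$ with a neighbourhood of the zero section in $(T^*M,d\lambda)$. By Stokes' theorem, $[\lambda|_{\operatorname{graph}f}]=s(f)$.

The next argument is due to Buhovsky and Seyfaddini; see [Bu, §2].

**Lemma 2.1.** *There is a constant $C$ such that $|s(f)|\le C\|f\|$ for all small $f\in\mathrm{Symp}$.*

*Proof.* Let $\dim M=2n$. An embedded loop has a neighbourhood modelled on a neighbourhood of $S^1\subset T^*S^1\times\mathbb C^{n-1}$. Thus $H_1(M)$ is generated by loops lying on finitely many Lagrangian tori.

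Let $T$ be one of these tori, with Weinstein coordinates $(q,p)\in T^n\times\mathbb R^n$. The torus $f(T)$ lies in $\{|p|\le C\|f\|\}$, and its Liouville class is $c=s(f)|_T\in\mathbb R^n$. Its translate by $-c$ is exact, so it meets the zero section [Gr]. Hence $|c|\le C\|f\|$. ∎

It follows that $|s(f)-s(g)|=|s(fg^{-1})|\le C\,d_{C^0}(f,g)$. So $s$ extends to a neighbourhood of the identity in $\mathrm{Sympeo}$, with the same additivity and the same bound.

The flux of a continuous path $f_t$ starting at the identity is defined as $\sum_i s(f_{t_{i+1}}f_{t_i}^{-1})$, for any sufficiently fine subdivision. By additivity it is independent of the subdivision and invariant under homotopies with fixed ends. For smooth isotopies it is the usual flux.

## 3. Results used from Floer theory

Let $\Lambda$ be the Novikov field of series $\sum c_iT^{\lambda_i}$ with $c_i\in\mathbb R$ and $\lambda_i\to\infty$. We complexify it when convenient. Write $\operatorname{val}$ for its valuation, $\Lambda_0=\{\operatorname{val}\ge0\}$ and $\Lambda_+=\{\operatorname{val}>0\}$.

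Let $X$ be a closed symplectic manifold with a fixed background for relative spin structures. A *brane* is a closed connected embedded Lagrangian with an orientation and a relative spin structure.

We use the Lagrangian Floer theory of Fukaya–Oh–Ohta–Ono [FOOO1], in the de Rham form of [F2]. Like Ono's theorem, our results therefore rest on virtual techniques. These enter only through (F1)–(F5).

**(F1) Construction** [F2, §3]. Finitely many pairwise transverse branes and a compatible $J$ determine a unital, $\mathbb Z/2$-graded, curved $A_\infty$ category over $\Lambda_0$. The space $\hom(L,L)$ is the completed de Rham complex, and $\hom(L,L')$ is free on $L\cap L'$.

The operations are $m_k=\sum_\beta T^{\omega(\beta)}m_{k,\beta}$, where $m_{k,\beta}$ is defined by integration over the moduli space of stable $J$-holomorphic polygons in class $\beta$. It vanishes if that space is empty. The exponents lie in a discrete submonoid of $\mathbb R_{\ge0}$. Constant discs give the de Rham algebra, up to the usual signs.

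A *bounding cochain* is an odd form $b$ with coefficients in $\Lambda_+$ such that $\sum_k m_k(b,\dots,b)=0$. An *object* is a brane with a bounding cochain. Inserting the bounding cochains into the $m_k$ defines the groups $HF$ over $\Lambda$ and their products.

**(F2) Invariance** [FOOO1, Chapters 4–5; F2, §§14–15]. The objects up to gauge equivalence, their Floer groups and their products do not depend on auxiliary choices. A Hamiltonian isotopy carries an object to an isomorphic one. Symplectomorphisms preserving the background act on the resulting cohomological category.

Write $\mathrm{Obj}(L)$ for the set of isomorphism classes of objects supported on $L$, allowing all brane structures and all bounding cochains. This set depends only on the Hamiltonian isotopy class of $L$.

**(F3) Divisor property.** For closed 1-forms $b$ on $L$ and $b'$ on $L'$ with coefficients in $\Lambda_+$, and a class $\beta$ of nonconstant strips,
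$$\sum_{k,l}m_{k+1+l,\beta}(b^{\otimes k},x,b'^{\otimes l})=\exp\Big(\int_{\partial_L\beta}b+\int_{\partial_{L'}\beta}b'\Big)\,m_{1,\beta}(x).$$
This is the usual consequence of compatibility with forgetting boundary marked points [F2, §3; F1, §13].

**(F4) The exact case.** For closed exact Lagrangians in a cotangent bundle, with a tame almost complex structure of contact type at infinity, the counts in (F1) compute the classical Floer groups and products. The same holds with rank-one local coefficients. This is independence of perturbations in a setting with no bubbling.

In particular, take two graphs of exact 1-forms in $T^*Q$, with the same brane structure. Their Floer cohomology twisted by a character $\rho$ is $H^*(Q;\rho)$. Changing a relative spin structure by a class in $H^1(L;\mathbb Z/2)$ amounts to twisting by the corresponding sign character.

**(F5) The diagonal** [FOOO2, Theorem 1.9]. For a closed symplectic manifold $Q$, the diagonal in $(Q\times Q,-\omega\oplus\omega)$ is wide. Here the background is $\mathrm{pr}_1^*TQ$. The cited proof is written with singular chains. Its two ingredients, the involution exchanging the factors and the surjectivity of $H^*(Q\times Q)\to H^*(Q)$, do not depend on the chain model.

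We also use the following theorem about cotangent bundles.

**(F6) Nearby Lagrangians** [Kr; Ab, Lemma C.1]. Let $Q$ be closed, connected and oriented. Every closed connected exact Lagrangian in $T^*Q$ has zero Maslov class. In the Fukaya category over $\mathbb Z$ with background $w_2(Q)$, it is isomorphic, up to shift, to the zero section with a rank-one local system.

### The local setting

In §§4–5, $Q\subset X$ is a fixed brane. Put $D_r=\{|p|<r\}\subset T^*Q$, and identify a neighbourhood of $Q$ with $D_{3R}$. Choose a compatible $J$ on $T^*Q$ that is of contact type on $\{|p|\ge R\}$. Use the same letter for a compatible structure on $X$ that agrees with it on $D_{2R}$.

Call a stable polygon with boundary in $D_R$ *local* if it lies in $D_{2R}$. By the maximum principle, the local polygons are exactly the polygons in $T^*Q$.

A non-local polygon passes through $\{|p|=3R/2\}$, at a definite distance from its boundary. The monotonicity lemma therefore gives $\hbar>0$, **independent of the Lagrangians in $D_R$**, such that
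$$\text{every non-local stable polygon has area at least }\hbar.\tag{1}$$

A local disc on an exact Lagrangian, or on the graph of a closed 1-form, has zero area and is constant.

## 4. A finiteness theorem

Put $\nu=\dim H^*(Q;\mathbb R)$. Fix a closed ball $B\subset Q$ and a linear choice $a\mapsto\alpha(a)$ of closed representatives of $H^1(Q;\mathbb R)$ that vanish on $B$. For small $a$, let $Q_a$ be the graph of $\alpha(a)$. Any graph in $D_R$ of a closed form in class $a$ is Hamiltonian isotopic to $Q_a$.

**Proposition 4.1.** *There are an integer $k$ and a neighbourhood $\mathcal O$ of $0\in H^1(Q;\mathbb R)$ with the following property. If $K$ is an object with $\dim HF(K,K)\ge\nu$, then $[K]\in\mathrm{Obj}(Q_a)$ for at most $k$ classes $a\in\mathcal O$.*

As in [O1], we use the drop in rank of twisted cohomology. The difficulty is that the bounding cochains are unknown. We get around it by comparing many objects at once, with a rank argument of the kind used in the polynomial method in combinatorics.

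Let $H=H_1(Q;\mathbb Z)$. Regard the elements $\sum c_hz^h$ of $\mathbb C[H]$ as functions on $\mathrm{Hom}(H,\mathbb C^\times)$, and put
$$Z=\{\rho\in\mathrm{Hom}(H,\mathbb C^\times):\dim H^*(Q;\rho)\ge\nu\}.$$

**Lemma 4.2.** *There is $\theta\in\mathbb C[H]$ with $\theta(1)=1$ and $\theta=0$ on $Z\setminus\{1\}$.*

*Proof.* Each function $\dim H^p(Q;\rho)$ is upper semicontinuous in the Zariski topology. So $Z$ is closed, and the set where $\dim H^p(Q;\rho)\le b_p(Q)$ for all $p$ is open. Since $H^0(Q;\rho)=0$ for $\rho\ne1$, this open set meets $Z$ exactly in $\{1\}$. Hence $Z\setminus\{1\}$ is Zariski closed. ∎

*Proof of Proposition 4.1.* Let $k$ be the number of monomials in $\theta$.

**Step 1: choices.** Take a Morse function $g$ with all its critical points in $\operatorname{int}B$, and let $N$ be their number. Put $\eta=\hbar/(4N)$.

Choose distinct small multiples $g_0,\dots,g_k$ of $g$, perturbed slightly inside $B$ to avoid triple intersections. We arrange that:

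- each $g_j-g_i$ with $i\ne j$ is Morse, has $N$ critical points, all in $\operatorname{int}B$, and has oscillation at most $\eta$;
- the graphs $E_j$ of $dg_j$ lie in $D_R$.

Over $Q\setminus\operatorname{int}B$ the $E_j$ are disjoint. Choose functions $\kappa_j\in C_c^\infty(D_R)$ that equal $\delta_{ij}$ on that part of $E_i$.

We now use Fukaya's trick [F1]. For $\mathbf a=(a_0,\dots,a_k)$ put
$$\Psi_{\mathbf a}(q,p)=\Big(q,\ p+\sum_j\kappa_j(q,p)\,\alpha(a_j)_q\Big).$$
Fix $r>0$ so small that the following holds whenever all $|a_j|,|a'_j|\le r$: the map $\Psi_{\mathbf a}$ is a diffeomorphism, and $(\Psi_{\mathbf a'}\Psi_{\mathbf a}^{-1})_*J$ is tame.

The map $\Psi_{\mathbf a}$ is the identity over $B$. It takes $E_j$ to
$$L_j=\operatorname{graph}(dg_j+\alpha(a_j)).$$

Suppose that $a_0,\dots,a_k$ are distinct, that $|a_j|\le r$, and that $[K]\in\mathrm{Obj}(Q_{a_j})$ for all $j$. By (F2), each $L_j$ supports an object $(L_j,b_j)\cong K$. We derive a contradiction when the $a_j$ are small enough, with a threshold independent of $K$.

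**Step 2: local strips.** Fix $i\ne j$. The $N$ generators $x$ of $\hom(L_i,L_j)$ have integer Morse gradings $|x|$. A local strip with input $x$ and output $y$ has index $|y|-|x|$.

The oriented boundary of such a strip $u$ runs from $x$ to $y$ on $L_j$ and returns on $L_i$. Project the first arc to $Q$ and close it up inside $B$. This gives a class $h(u)\in H$, and the second arc gives $-h(u)$. By Stokes' theorem,
$$\omega(u)=(g_j-g_i)(y)-(g_j-g_i)(x)+(a_j-a_i)(h(u)).\tag{2}$$

The strip $\Psi_{\mathbf a'}\Psi_{\mathbf a}^{-1}\circ u$ is holomorphic for a tame structure. So the right side of (2) remains nonnegative when $\mathbf a$ is replaced by any admissible $\mathbf a'$. Consequently $h(u)$ lies in the fixed finite set
$$S=\{h\in H:\ |a(h)|\le\eta\ \text{ whenever }|a|\le r\}.$$
In particular $\omega(u)\le3\eta<\hbar$. By (1), the local strips are exactly the strips of area less than $\hbar$.

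Let $\epsilon_j:H\to\{\pm1\}$ compare the relative spin structure of $L_j$ with that of $Q$. Let $n_\beta$ be the count of local index-one strips in class $\beta$. Define an $N\times N$ matrix over $\mathbb C[H]$ by
$$\mathsf D_{yx}=\sum_{\beta:\,x\to y}n_\beta\,(\epsilon_i\epsilon_j)(h(\beta))\,z^{h(\beta)}.$$
Its entries are supported in $S$, and they vanish unless $|y|=|x|+1$.

The map $\Psi_{\mathbf a}^{-1}$ identifies the local strips with the strips for the exact pair $(E_i,E_j)$ and a tame structure. By (F4), $\mathsf D(\rho)$ is a differential with cohomology $H^*(Q;\rho)$. Put $m=(N-\nu)/2+1$. Then
$$Z\text{ is the common zero set of the }m\times m\text{ minors of }\mathsf D.\tag{3}$$

**Step 3: the full differential.** There are no nonconstant discs on $L_j$ of area less than $\hbar$. The Maurer–Cartan equation therefore shows that the 1-form part of $b_j$ is closed modulo $T^\hbar$.

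Discard the terms of this 1-form of valuation at least $\hbar$, and regard the result as a closed form $b_j^1$ on $Q$. On $B$ write $b^1_j=dw_j$, with $w_j$ taking values in $\Lambda_+$. Define a character $\chi_j:H\to\Lambda^\times$ by
$$\chi_j(h)=\epsilon_j(h)\,T^{a_j(h)}\exp\langle[b_j^1],h\rangle.$$
It depends only on the $j$-th object. Put $\chi=\chi_j/\chi_i$.

Let $\partial$ be the Floer differential of the pair $(L_i,b_i),(L_j,b_j)$ in $X$. It is an $N\times N$ matrix over $\Lambda_0$, and modulo $T^\hbar$ only local strips contribute to it.

Strips of index $\mu$ with $l$ extra boundary points form a space of virtual dimension $\mu-1+l$. A product of $l$ odd forms has degree at least $l$. Thus classes with $\mu\le0$ contribute nothing, and for $\mu=1$ only the 1-form parts contribute. By (F3) and (2), modulo $T^\hbar$,
$$\partial_{yx}\equiv\begin{cases}0,&|y|-|x|\le0,\\ c(y)\,c(x)^{-1}\,\mathsf D_{yx}(\chi),&|y|-|x|=1,\end{cases}\tag{4}$$
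where $c(x)=T^{(g_j-g_i)(x)}\exp\big((w_j-w_i)(x)\big)$.

Since $N-2\operatorname{rank}\partial=\dim HF(K,K)\ge\nu$, all $m\times m$ minors of $\partial$ vanish.

Let $P$ be a nonzero $m\times m$ minor of $\mathsf D$, with rows $I$ and columns $I'$. Then $\sum_I|y|-\sum_{I'}|x|=m$. Expand the corresponding minor of $\partial$. By (4), a term that survives modulo $T^\hbar$ has all its $m$ degree differences at least one, so they all equal one. Hence
$$0\equiv P(\chi)\prod_{y\in I}c(y)\prod_{x\in I'}c(x)^{-1}\pmod{T^\hbar}.$$
Since $m\le N$, every $m\times m$ minor $P$ of $\mathsf D$ satisfies
$$\operatorname{val}P(\chi)\ge\hbar-m\eta\ge\hbar/2.\tag{5}$$

**Step 4: the Nullstellensatz.** Fix generators $h_1,\dots,h_d$ of $H$. Each function $\theta\cdot(z^{h_l}-1)$ vanishes on $Z$. By (3),
$$\big(\theta\cdot(z^{h_l}-1)\big)^e=\sum_PA_P\,P\tag{6}$$
for some $e\ge1$ and some $A_P\in\mathbb C[H]$.

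The effective Nullstellensatz [Ko] bounds the exponent and the degrees of the coefficients in such an identity. The bound depends only on the number of variables and on the degrees of the given polynomials. Present $\mathbb C[H]$ as a fixed quotient of a polynomial ring. The minors have bounded degree, because the entries of $\mathsf D$ are supported in $S$. So we may take all the $A_P$ to be supported in a finite set $S'\subset H$ that is independent of $K$ and $\mathbf a$.

Let $\mathcal O$ be the set of $a$ with $|a|<r$ and $|a(h)|<\hbar/8$ for all $h\in S'$. If all the $a_j$ lie in $\mathcal O$, then $\operatorname{val}A_P(\chi)\ge-\hbar/4$. By (5) and (6),
$$\operatorname{val}\theta(\chi)+\operatorname{val}(\chi(h_l)-1)>0\quad\text{for every }l.$$
Since $a_i\ne a_j$, some $\chi(h_l)$ has nonzero valuation. For that $l$ we have $\operatorname{val}(\chi(h_l)-1)\le0$. Therefore
$$\operatorname{val}\theta(\chi_j/\chi_i)>0\qquad\text{for all }i\ne j.$$

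**Step 5: the contradiction.** Consider the $(k+1)\times(k+1)$ matrix $\Theta_{ij}=\theta(\chi_j/\chi_i)$. Its diagonal entries equal $1$ and its other entries have positive valuation, so it is invertible. On the other hand,
$$\Theta_{ij}=\sum_h\theta_h\,\chi_i(h)^{-1}\chi_j(h)$$
expresses it as a sum of $k$ matrices of rank one. This is impossible. ∎

**Proof of Theorem C.** Let $L$ support a wide object $K$. Suppose that Lagrangians $L_n$ in its Hamiltonian orbit converge in $C^1$ to a Lagrangian $Q$. For large $n$, $L_n$ is the graph of a closed form on $Q$, with class $a_n\to0$. In particular, $Q$ is diffeomorphic to $L$ and admits a brane structure.

We have $[K]\in\mathrm{Obj}(L_n)=\mathrm{Obj}(Q_{a_n})$. By Proposition 4.1, the $a_n$ take only finitely many values, so $a_n=0$ for large $n$. Then $Q$ is Hamiltonian isotopic to $L_n$, and hence to $L$. ∎

## 5. Lifting isomorphisms from the cotangent bundle

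We keep the local setting of §3.

**Proposition 5.1.** *Let $L_0,L_1\subset D_R$ be transverse closed connected exact Lagrangians, with $\lambda|_{L_i}=dF_i$. Suppose that $|F_1-F_0|\le\hbar/8$ on $L_0\cap L_1$. Then $\mathrm{Obj}(L_0)=\mathrm{Obj}(L_1)$ in $X$.*

We solve for a bounding cochain and a cocycle simultaneously, adapting Fukaya's cyclic element argument [F2, §6].

*Proof.* By symmetry, it suffices to start with an object $(L_0,b_0)$ and find an isomorphic object on $L_1$.

The local systems in (F6) are sign characters of $\pi_1(Q)$. They can be absorbed into the relative spin structure, and a shift can be absorbed into the orientation. So we may choose the brane structure on $L_1$ to make $L_0$ and $L_1$ isomorphic in the $\mathbb Z/2$-graded exact category of $T^*Q$.

**Step 1: rescaling.** For a generator $x\in\hom(L_i,L_j)$ with $i\ne j$, put $A(x)=F_j(x)-F_i(x)$. Put $A=0$ on differential forms. By Stokes' theorem, a local polygon has area
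$$A(\text{output})-\sum A(\text{inputs}).$$
Replace each generator $x$ by $T^{A(x)}x$, and use the $\Lambda_0$-lattices spanned by the new generators.

We need only the operations whose polygons have at most two corners, counting both inputs and output. They may have any number of differential form inputs. Among these polygons, the local ones have area at most $\hbar/4$ and now carry the weight $T^0$. By (1), the others now carry an exponent of at least $3\hbar/4$.

These operations therefore preserve the new lattices. Modulo $\Lambda_+$, they reduce to the corresponding operations $\bar m_k$ in $T^*Q$.

By (F4), there is an even cocycle $\bar e$ in the reduced complex $\hom(L_0,L_1)$ that represents an isomorphism. In particular,
$$\phi=\bar m_2(\bar e,\cdot)$$
is a quasi-isomorphism from $\Omega^*(L_1)$ to this reduced complex. With the sign conventions of [FOOO1], $\bar m_1\phi=\phi\,\bar m_1$.

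**Step 2: solving order by order.** Let $b$ be an odd form on $L_1$ with coefficients in $\Lambda_+$. Write $m^b_k$ for the operations with $b_0$ inserted on $L_0$ and $b$ inserted on $L_1$. Put $W(b)=\sum_k m_k(b,\dots,b)$. Since $b_0$ is a bounding cochain, the $A_\infty$ relations give
$$m_1^b\,W(b)=0,\qquad m_1^bm_1^b\,e=m_2^b(e,W(b))\tag{7}$$
for every even $e\in\hom(L_0,L_1)$. We seek $b$ and $e\equiv\bar e\pmod{\Lambda_+}$ such that
$$W(b)=0,\qquad m_1^be=0.$$

The exponents in $b_0$ and in the rescaled operations of Step 1 lie in a discrete monoid $\{0=\lambda_0<\lambda_1<\cdots\}$. The pair $(b,e)=(0,\bar e)$ solves both equations modulo $T^{\lambda_1}$.

Suppose that $(b,e)$ has exponents in this monoid and solves both equations modulo $T^{\lambda_n}$, where $n\ge1$. Let $o_1$ and $o_2$ be the coefficients of $T^{\lambda_n}$ in $W(b)$ and in $m^b_1e$. By (7),
$$\bar m_1o_1=0,\qquad\bar m_1o_2=\phi(o_1).$$

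Since $\phi$ is injective on cohomology, $o_1=-\bar m_1y_1$ for some odd form $y_1$. Then $o_2+\phi(y_1)$ is closed. Since $\phi$ is surjective on cohomology,
$$o_2+\phi(y_1)=-\phi(y_2)-\bar m_1v$$
for some closed odd form $y_2$ and some even $v$.

Replace $b$ by $b+T^{\lambda_n}(y_1+y_2)$ and $e$ by $e+T^{\lambda_n}v$. This adds $\bar m_1y_1$ to $o_1$, and adds $\phi(y_1+y_2)+\bar m_1v$ to $o_2$. So both equations now hold modulo $T^{\lambda_{n+1}}$.

In the limit we obtain a bounding cochain $b_1$ on $L_1$ and a cocycle $e$ from $(L_0,b_0)$ to $(L_1,b_1)$.

**Step 3: invertibility.** Composition with $e$, on either side, gives chain maps
$$\hom(L_1,L_0)\to\hom(L_0,L_0),\qquad\hom(L_1,L_0)\to\hom(L_1,L_1).$$
These involve only polygons with two corners, so they preserve the lattices. Their reductions are the compositions with $\bar e$, which are quasi-isomorphisms.

Their mapping cones thus have acyclic reductions. Finding primitives order by order shows that the cones are themselves acyclic. Hence both units lie in the images on cohomology. So $[e]$ has a left inverse and a right inverse, and is an isomorphism. ∎

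## 6. Proofs of Theorem A and Corollary B

Put $Q=M\times M\times M$ with the product symplectic form. Let $X=Q\times Q$, with the form negated on the first factor and with background $\mathrm{pr}_1^*TQ$. Identify $Q$ with the diagonal $\Delta\subset X$.

The group $\mathrm{Symp}(Q)$ acts on isomorphism classes of objects through $F\mapsto\mathrm{id}\times F$. Let
$$\mathcal N=\{F\in\mathrm{Symp}(Q):\ \mathrm{Obj}(\operatorname{graph}F)=\mathrm{Obj}(\Delta)\}.$$
This is the stabilizer of the set $\mathrm{Obj}(\Delta)$, so it is a subgroup. It contains $\mathrm{Ham}(Q)$ by (F2).

For $f\in\mathrm{Symp}(M)$, let $f^{(i)}\in\mathrm{Symp}(Q)$ act by $f$ on the $i$-th factor.

**Lemma 6.1.** *There is $\delta>0$ such that $(f^{(j)})^{-1}f^{(i)}\in\mathcal N$ whenever $i\ne j$, $\|f\|<\delta$ and $s(f)=0$.*

*Proof.* We use the swap trick of Buhovsky, Humilière and Seyfaddini [BHS]. Fix a point $q_0=(x_0,x_0,x_0)\in Q$. In product Darboux coordinates at $q_0$, the transposition of the factors $i$ and $j$ is unitary. The unitary group is connected, so some fixed $h\in\mathrm{Ham}(Q)$ agrees with this transposition near $q_0$. Put
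$$\Phi=(f^{(j)})^{-1}\,h\,f^{(i)}\,h^{-1}.$$

For small $\delta$, the map $\Phi$ is the identity on a fixed neighbourhood $O$ of $q_0$. It also satisfies $\|\Phi\|\le C\delta$ and $s(\Phi)=0$. Since $\mathrm{Ham}(Q)$ is normal in $\mathrm{Symp}(Q)$, it suffices to show that $\Phi\in\mathcal N$.

Fix a closed ball $B\subset\operatorname{int}O$. Fix a Morse function $g$ on $Q$ with all its critical points in $\operatorname{int}B$, and with $|g|\le\hbar/8$ and $|dg|<R$. Let $L_0=\operatorname{graph}dg$, and let $L_1=\operatorname{graph}\Phi$, viewed in $T^*Q$. Both are exact. For small $\delta$:

- the part of $L_1$ over $B$ is exactly the zero section;
- $L_1$ lies in $\{|p|<\min_{Q\setminus\operatorname{int}B}|dg|\}$.

So $L_0$ and $L_1$ meet transversely, exactly at the critical points of $g$. Take $F_0=g$, and normalize the primitive $F_1$ to vanish over $B$. Proposition 5.1 gives $\mathrm{Obj}(L_1)=\mathrm{Obj}(L_0)=\mathrm{Obj}(\Delta)$. ∎

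The map $f\mapsto f\times f^{-1}$ is not a homomorphism. The third factor of $M$ repairs this.

**Lemma 6.2.** *Let $E=e_1\cdots e_m$, where $e_l\in\mathrm{Symp}(M)$, $\|e_l\|<\delta$ and $s(e_l)=0$. Then $E\times\mathrm{id}\times E^{-1}\in\mathcal N$.*

*Proof.* Put $E'=e_1^{-1}\cdots e_m^{-1}$. By Lemma 6.1, $\mathcal N$ contains
$$\prod_l(e_l\times e_l^{-1}\times\mathrm{id})=E\times E'\times\mathrm{id}\qquad\text{and}\qquad\prod_l(\mathrm{id}\times e_l^{-1}\times e_l)=\mathrm{id}\times E'\times E.$$
Multiply the first by the inverse of the second. ∎

### Discreteness of $\Gamma(\varepsilon)$

Let $\psi_a$ be the time-one map of the symplectic vector field dual to the harmonic form in class $a$. Then $\|\psi_a\|\le C|a|$, and $s(\psi_a)=a$ for small $a$.

An isotopy with zero flux ends in $\mathrm{Ham}$ [Ba]. Hence $\psi_a\psi_b\equiv\psi_{a+b}$ modulo $\mathrm{Ham}$. For the same reason, $\psi_a$ commutes modulo $\mathrm{Ham}$ with every symplectomorphism that acts trivially on $H^1(M;\mathbb R)$. This includes all $C^0$-small ones.

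Let $\Gamma^{\rm sm}(\varepsilon)\subset\Gamma(\varepsilon)$ be the subgroup defined by relations $f_1\cdots f_m=\mathrm{id}$ with all $f_l\in\mathrm{Symp}$. Given such a relation, put
$$a_l=s(f_l),\qquad a=\sum_l a_l,\qquad e_l=\psi_{a_l}^{-1}f_l.$$
Then $s(e_l)=0$, and Lemma 2.1 gives $\|e_l\|\le C'\varepsilon$. Take $\varepsilon<\delta/C'$.

Modulo $\mathrm{Ham}$, the relation reads $\psi_a\,e_1\cdots e_m\equiv\mathrm{id}$. Lemma 6.2 therefore gives
$$\psi_a\times\mathrm{id}\times\psi_a^{-1}\in\mathcal N\qquad\text{for every }a\in\Gamma^{\rm sm}(\varepsilon).$$

When $a$ is small, the graph of this map is $C^1$-close to $\Delta$. It is then the graph of a closed 1-form on $Q$ in class $(a,0,-a)$. Let $K$ be the wide object on $\Delta$ given by (F5). Then
$$[K]\in\mathrm{Obj}(Q_{(a,0,-a)}).$$
By Proposition 4.1, some neighbourhood of $0$ contains only finitely many elements of $\Gamma^{\rm sm}(\varepsilon)$. So this group is discrete, and hence closed.

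Now take a relation $f_1\cdots f_m=\mathrm{id}$ in $\mathrm{Sympeo}$ with $\|f_l\|<\varepsilon$. Approximate each $f_l$ by some $f_l'\in\mathrm{Symp}$, and append the factor $f'_{m+1}=(f'_1\cdots f'_m)^{-1}$. This factor tends to the identity as the approximation improves. By continuity of $s$, the sum $\sum s(f_l)$ lies in the closure of $\Gamma^{\rm sm}(\varepsilon)$. Thus
$$\Gamma(\varepsilon)=\Gamma^{\rm sm}(\varepsilon),$$
and $\Gamma(\varepsilon)$ is discrete.

### The remaining assertions of Theorem A

Subdividing a continuous loop in $\mathrm{Sympeo}$ gives a relation among $\varepsilon$-small elements. So its flux lies in $\Gamma(\varepsilon)$. This proves part 1.

By the definition of $\Gamma(\varepsilon)$, the rule
$$f_1\cdots f_m\longmapsto\sum_l s(f_l)\pmod{\Gamma(\varepsilon)}$$
is a well-defined homomorphism on $\mathcal G_\varepsilon$. It is continuous because it equals $s$ near the identity. On $\mathrm{Symp}_0$ it is induced by the usual flux, so it is surjective and kills $\mathrm{Ham}$. Its target is Hausdorff, so it also kills $\overline{\mathrm{Ham}}$. This proves part 2 and the inclusion $\Gamma_0\subset\Gamma(\varepsilon)$.

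If $f\in\overline{\mathrm{Ham}}$ is small, then $s(f)\in\Gamma(\varepsilon)$ and $|s(f)|\le C\|f\|$. Discreteness gives part 3.

Finally, a smooth relation $f_1\cdots f_m=\mathrm{id}$ determines a loop of maps $\ell$. It is obtained by concatenating the homotopies $c_{f_l}(t,f_{l+1}\cdots f_m(x))$ for $l=m,\dots,1$. The flux of $\ell$ is $\sum s(f_l)$. Hence $\Gamma(\varepsilon)=\Gamma^{\rm sm}(\varepsilon)\subset\Gamma_{\rm top}$. ∎

### Proof of Corollary B

We first show that $c_1$ vanishes on the tori swept out by the loop $\ell$ just constructed.

For a small $f\in\mathrm{Symp}$, symplectic parallel transport along $c_f$ identifies $f^*TM$ with $TM$. This turns $df$ into a symplectic automorphism of $TM$. Its Maslov index along loops is a class $\mu(f)\in H^1(M;\mathbb Z)$, and the Maslov class of $\operatorname{graph}f\subset T^*M$ is $\pm2\mu(f)$. A translate of this graph by a closed 1-form is exact, so $\mu(f)=0$ by (F6).

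Over the torus swept out by a loop $\gamma$, the clutching function of $TM$ is the composite of these parallel transports. The composite of the $df_l$ is the identity. So the Chern number of the torus is $\pm\sum_l\mu(f_l)(\gamma)=0$. By subdivision, the same holds for loops in $\mathrm{Symp}_0$.

In case (i), $\omega$ therefore vanishes on all these tori, and $\Gamma(\varepsilon)=0$.

In case (ii), choose a loop $\ell'$ in $\mathrm{Symp}_0$ with the same orbit class as $\ell$. The loop $\ell-\ell'$ has contractible orbits, so the tori that it sweeps out are homologous to spheres. On these tori $\omega=\kappa c_1=0$. Hence $\mathrm{Flux}(\ell)=\mathrm{Flux}(\ell')\in\Gamma$.

In both cases $\Gamma(\varepsilon)=\Gamma$, and the remaining claims follow from Theorem A. ∎
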